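# On the classes of real multiplication cycles in the moduli space of abelian varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper, we study the cohomology classes of the loci of abelian varieties with real multiplication by a quadratic field. Let $\mathcal A_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$, and let $\lambda_1,\dots,\lambda_g$ be the Chern classes of its Hodge bundle. A class in the rational cohomology ring, or in the rational Chow ring, of $\mathcal A_g$ is *tautological* if it is a polynomial in the $\lambda_i$ (see [vdG]).

By [D-L], the Noether–Lefschetz locus of $\mathcal A_g$, where the Picard number exceeds one, has components of two kinds. Those of the first kind parametrize nonsimple abelian varieties. Those of the second kind parametrize abelian varieties with real multiplication. The problem is to decide which components have tautological classes.

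For the first kind, Canning, Oprea and Pandharipande [C-O-P] proved that $\mathcal A_1\times\mathcal A_5$ is not tautological in the Chow ring of $\mathcal A_6$. Iribar López [IL] proved the same for $\mathcal A_1\times\mathcal A_{g-1}$, for $g=12$ and for even $g\ge16$. For the second kind, the tautological part of the class is considered in [C-M-O-P]. As far as we know, no such component has been shown to be nontautological.

Let $g$ be even, and let $E$ be a real quadratic field of discriminant $D$. Denote by $Z_{g,D}\subset\mathcal A_g$ the locus of abelian varieties on which the ring of integers of $E$ acts by symmetric endomorphisms. It is irreducible, of codimension $g^2/4$. For $g=2$ it is a Humbert surface. The proofs in [C-O-P] and [IL] pull the class back to the moduli space of curves. For $g\ge12$ this cannot detect $Z_{g,D}$, because $g^2/4>3g-3$. Our main result is

**THEOREM A.** *For every real quadratic field $E$ and every even $g\ge5\sqrt D$, the class of $Z_{g,D}$ in $H^{g^2/2}(\mathcal A_g,\mathbb Q)$ is not tautological. Hence its class in the Chow ring is not tautological.*

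For many fields we can treat all $g$.

**THEOREM B.** *Assume that $D\equiv2\pmod 3$ and that the class number of $\mathbb Q(\sqrt{-3D})$ is prime to $3$. Then the cohomology class of $Z_{g,D}$ is not tautological, for every even $g\ge6$. These hypotheses hold for a set of real quadratic fields of lower density at least $3/16$, which includes $D=5,8,17$.*

The bound $6$ is sharp. For $g\le5$, the intersection cohomology of the Satake compactification is tautological [H-T], and hence so is the cohomology class of every algebraic cycle on $\mathcal A_g$.

The obstruction behind both theorems is a central value. Let $\chi_D$ be the quadratic character of $E$.

**THEOREM C.** *Let $g\ge6$ be even. Assume that some cuspidal Hecke eigenform $f$ of weight $2g$ for $\mathrm{SL}_2(\mathbb Z)$ satisfies*
$$L(g,f)\,L(g,f\otimes\chi_D)\ne0 .\tag{0.1}$$
*Then the cohomology class of $Z_{g,D}$ is not tautological.*

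For a nonmaximal order, the real multiplication locus may have several irreducible components. We call them *real multiplication cycles of discriminant $D$*, where $D$ is now the discriminant of the order. Let $\nu(D)$ be the number of integral forms $aX^2+bXY+cY^2$ of discriminant $D$ with $a>0>c$. We have $\nu(D)=O_\varepsilon(D^{1/2+\varepsilon})$.

**THEOREM D.** *Let $Z_1,\dots,Z_s\subset\mathcal A_g$ be real multiplication cycles of discriminants $D_1,\dots,D_s$, such that the fields $\mathbb Q(\sqrt{D_i})$ are distinct. If*
$$g>\big(1+\nu(D_1)+\dots+\nu(D_s)\big)^2,$$
*then their cohomology classes are linearly independent modulo tautological classes.*

*Remark.* For a field not covered by Theorem B, the finitely many even $g$ with $6\le g<5\sqrt D$ are settled only when (0.1) can be checked. We do not treat totally real fields of degree greater than two.

Here is an outline of the proofs. We restrict a class to the stabilizer of an isotropic plane, multiply it by an explicit closed form on the unipotent radical, and integrate along that radical. This is a cohomological constant term, and it annihilates the tautological classes. It carries $Z_{g,D}$ to the product of $Z_{g-2,D}$ with the cycle
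$$\sum_{\operatorname{disc}Q=D}\gamma_Q\otimes Q^{g-1}\tag{0.2}$$
of closed geodesics on the modular curve, with polynomial coefficients. The class of $Z_{g-2,D}$ is nonzero, by proportionality. So it remains to show that the class of (0.2) is nonzero.

The reduction of a period over a symmetric subgroup to a period on a Levi subgroup goes back to Jacquet and Rallis [J-R]. For $\mathrm{Sp}_{2n}\times\mathrm{Sp}_{2n}\subset\mathrm{Sp}_{4n}$, which is the split form of our pair, and for residues of Eisenstein series, it is Theorem 2 of [G-R-S]. Funke and Millson [F-M] showed that special cohomology classes of orthogonal groups acquire coefficients at the boundary. The polynomials and periodic functions which we use to detect (0.2) are those of [K-Z2] and [Z2]. The use of class numbers modulo $3$ to obtain nonvanishing in all weights is due to Kohnen [K2].

Section 1 constructs the constant term and evaluates it on real multiplication cycles. Section 2 removes the factor $\mathcal A_{g-2}$. Section 3 studies the cycles (0.2) and proves the four theorems.

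## 1. A constant term for real multiplication cycles

**1.** *The cycles.* We use real coefficients for cohomology. This does not affect linear relations among rational classes.

Let $g=2n$. Let $\Lambda$ be a lattice of rank $2g$ with a unimodular alternating form $\langle\,,\rangle$, and put $\Gamma=\mathrm{Sp}(\Lambda)$. The Siegel space $\mathfrak H_g$ is the set of complex structures $J$ on $\Lambda_{\mathbb R}$ which preserve the form and for which $|v|_J^2=\langle v,Jv\rangle$ is positive definite. Then $\mathcal A_g=\Gamma\backslash\mathfrak H_g$, and the Hodge bundle is dual to the bundle with fibres $(\Lambda_{\mathbb R},J)$.

By a *discriminant* we mean a positive nonsquare integer $D\equiv0,1\pmod4$. Let $X_{g,D}$ be the set of endomorphisms $x$ of $\Lambda$ such that
$$\langle xv,w\rangle=\langle v,xw\rangle,\qquad x^2=D,\qquad \tfrac12(D+x)\in\operatorname{End}\Lambda .$$
Such an $x$ makes $\Lambda$ a module over the order $\mathcal O$ of discriminant $D$ in $E=\mathbb Q(\sqrt D)$. Since $\langle xv,v\rangle=\langle v,xv\rangle=-\langle xv,v\rangle$, every $E$-line in $\Lambda_{\mathbb Q}$ is isotropic.

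The two eigenspaces of $x$ in $\Lambda_{\mathbb R}$ are orthogonal, and each has dimension $g$. Hence
$$\mathfrak H_x=\{J\in\mathfrak H_g\mid Jx=xJ\}\cong\mathfrak H_n\times\mathfrak H_n$$
has complex codimension $n^2$. We have
$$|xv|_J^2=D\,|v|_J^2\qquad(J\in\mathfrak H_x),\tag{1.1}$$
so the family $\{\mathfrak H_x\}$ is locally finite. The real multiplication cycles of discriminant $D$ are the images of the $\mathfrak H_x$ in $\mathcal A_g$.

The group $\Gamma$ has finitely many orbits on $X_{g,D}$ ([B-HC, Th. 6.9]). For an orbit $\mathcal X$, denote by $[\mathcal X]\in H^{2n^2}(\mathcal A_g)$ the class of the invariant cycle $\sum_{x\in\mathcal X}\mathfrak H_x$. It is a positive multiple of the class of the corresponding real multiplication cycle.

**2.** *The stabilizer of an isotropic plane.* From now on $g\ge4$. Fix a decomposition
$$\Lambda=U\oplus\Lambda'\oplus U^-,\tag{1.2}$$
where $U$ and $U^-$ are isotropic of rank two and in duality, and $\Lambda'$ is the orthogonal complement of their sum. Let $N$ be the unipotent radical of the stabilizer of $U$. It has dimension $4g-5$. For $R=\mathbb Z,\mathbb Q,\mathbb R$, the group $N(R)$ acts simply transitively on the isotropic complements to $U_R^\perp$ in $\Lambda_R$.

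Fix a basis $u_1,u_2$ of $U$, with coordinates $X,Y$. To a form $Q=aX^2+bXY+cY^2$ attach the endomorphism
$$x_Q=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix},\qquad\text{so that}\qquad Q(v)=\tfrac12\det(v,x_Qv).$$
Suppose that $x\in X_{g,D}$ preserves $U$. Then $x|_U=x_Q$, for an integral form $Q$ of discriminant $D$. Also, $x$ induces an element $x'\in X_{g-2,D}$ on $U^\perp/U=\Lambda'$. We say that $x$ has *type* $(Q,x')$. For each pair $(Q,x')$, exactly one element $x(Q,x')$ of this type preserves the three summands of (1.2). Denote the centralizer of $x$ in $N$ by $N_x$.

**LEMMA 1.** *Let $x\in X_{g,D}$.*

1. *Some $\Gamma$-conjugate of $x$ preserves $U$.*
2. *If $x$ has type $(Q,x')$, then it is conjugate to $x(Q,x')$ under $N(\mathbb Q)$.*
3. *If $D$ is fundamental, then part 2 holds with $N(\mathbb Z)$, and $X_{h,D}$ is a single orbit of $\mathrm{Sp}_{2h}(\mathbb Z)$, for every even $h\ge2$.*

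*Proof.* An $E$-line meets $\Lambda$ in a primitive isotropic sublattice of rank two, and $\Gamma$ is transitive on such sublattices. This gives part 1.

For part 2, choose an $E$-linear section of $\Lambda_{\mathbb Q}\to\Lambda_{\mathbb Q}/U_{\mathbb Q}^\perp$. Its image is an $E$-line, so it is isotropic. Hence it equals $uU^-_{\mathbb Q}$, with $u\in N(\mathbb Q)$. Then $u^{-1}xu$ preserves $U_{\mathbb Q}$ and $U^-_{\mathbb Q}$, and, being self-adjoint, it preserves $\Lambda'_{\mathbb Q}$. Thus $u^{-1}xu=x(Q,x')$.

If $D$ is fundamental, the torsion-free $\mathcal O$-module $\Lambda/U^\perp$ is projective, so the section can be chosen over $\mathcal O$. Repeating this splitting writes $\Lambda$ as an orthogonal sum of $\mathcal O$-modules of rank two. On each of them, $\langle\,,\rangle$ is the trace of a perfect alternating $\mathcal O$-bilinear form with values in the inverse different $\mathfrak d^{-1}$. By the theorem of Steinitz, each of them is isomorphic to $\mathcal O\oplus\mathfrak d^{-1}$, with the determinant form. This proves transitivity. □

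We now introduce coordinates on $\mathfrak H_g$. For $J\in\mathfrak H_g$, the space $JU_{\mathbb R}$ is an isotropic complement to $U_{\mathbb R}^\perp$. So we may write uniquely $J=uJ_0u^{-1}$, with $u\in N(\mathbb R)$ and $J_0U_{\mathbb R}=U^-_{\mathbb R}$. The structure $J_0$ is determined by its restriction $J'\in\mathfrak H_{g-2}$ to $\Lambda'_{\mathbb R}$ and by the restriction of $|\cdot|^2_{J_0}$ to $U_{\mathbb R}$. Write the latter as
$$t\,q_z(X,Y),\qquad q_z(X,Y)=\frac{|X-zY|^2}{\operatorname{Im}z},$$
with $t>0$ and $z$ in the upper half-plane $\mathfrak h$. This gives a diffeomorphism
$$\mathfrak H_g\cong N(\mathbb R)\times\mathfrak h\times\mathfrak H_{g-2}\times\mathbb R_{>0},\qquad J\mapsto(u,z,J',t).\tag{1.3}$$
Put $M=\mathrm{SL}(U)\times\mathrm{Sp}(\Lambda')$. The group $N(\mathbb R)$ acts by left translation on the first factor. The group $M(\mathbb R)$ acts by conjugation on the first factor, and in the usual way on the next two. Both groups fix $t$.

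Let $\gamma_Q\subset\mathfrak h$ be the geodesic oriented from $(-b-\sqrt D)/2a$ to $(-b+\sqrt D)/2a$. These endpoints correspond to the eigenlines of $x_Q$ with eigenvalues $-\sqrt D$ and $\sqrt D$. Thus the orientation is compatible with the action of $\mathrm{SL}_2(\mathbb R)$. The points of $\gamma_Q$ are the $z$ for which $x_Q$ is self-adjoint with respect to $q_z$.

**LEMMA 2.**

1. *For $x=x(Q,x')$, we have $\mathfrak H_x=N_x(\mathbb R)\times\gamma_Q\times\mathfrak H_{x'}\times\mathbb R_{>0}$.*
2. *Let $C\subset\mathfrak h\times\mathfrak H_{g-2}$ be compact. There is $t_0>0$ such that every $x\in X_{g,D}$ for which $\mathfrak H_x$ meets $N(\mathbb R)\times C\times(0,t_0)$ preserves $U$.*

*Proof.* 1. If $J=uJ_0u^{-1}$ commutes with $x$, then $uU^-_{\mathbb R}=JU_{\mathbb R}$ is stable under $x$. As in Lemma 1, this gives $u^{-1}xu=x$. Next, $J_0$ commutes with $x$ exactly when $J'$ commutes with $x'$ and $x_Q$ is self-adjoint for $q_z$. This proves the formula.

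2. Let $(z,J')\in C$ and $t\le1$. Let $v\in\Lambda\setminus U$, with components $v'\in\Lambda'$ and $v^-\in U^-$. If $v^-\ne0$, then $|v|_J^2\ge t^{-1}q_z^*(v^-)$, where $q_z^*$ is the dual form. If $v^-=0$, then $v'\ne0$ and $|v|^2_J\ge|v'|^2_{J'}$. Hence $|v|_J^2\ge\delta$, with $\delta>0$ depending only on $C$.

If $J\in\mathfrak H_x$, then (1.1) gives $|xu_i|^2_J=Dt\,q_z(u_i)$. This is less than $\delta$ for small $t$. Thus $xu_1$ and $xu_2$ lie in $U$. □

**3.** *A closed form on $N$.* Identify $\mathfrak{sp}(\Lambda_{\mathbb R})$ with $\mathrm{Sym}^2\Lambda_{\mathbb R}$, letting $vw$ act by $y\mapsto\langle v,y\rangle w+\langle w,y\rangle v$. The Lie algebra of $N$ is
$$\mathfrak n=U_{\mathbb R}\Lambda'_{\mathbb R}\oplus\mathrm{Sym}^2U_{\mathbb R}.$$
The second summand is central, and
$$[vw,v_1w_1]=\langle w,w_1\rangle\,vv_1\qquad(v,v_1\in U_{\mathbb R},\ \ w,w_1\in\Lambda'_{\mathbb R}).$$

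We consider left-invariant differential forms on $N(\mathbb R)$ with coefficients in the polynomial ring $\mathrm{Sym}\,U_{\mathbb R}=\mathbb R[u_1,u_2]$. The derivations $\partial_i=\partial/\partial u_i$ act on the coefficients. Let $\theta$ be the $1$-form given by the projection $\mathfrak n\to\mathrm{Sym}^2U_{\mathbb R}$, and put $\Omega=-d\theta$. Thus $\Omega(\xi,\xi')=[\xi,\xi']$. Define
$$\omega=\Omega^{g-2}\wedge\partial_1\theta\wedge\partial_2\theta .\tag{1.4}$$
This is a form of degree $2g-2$, defined over $\mathbb Q$, with coefficients in
$$V=\mathrm{Sym}^{2g-2}U_{\mathbb R}.$$
We identify $V$ with the space of binary forms of degree $2g-2$ in $X,Y$, by means of $v\mapsto\det(v,\cdot)$.

The forms $\theta$ and $\Omega$ are equivariant under $\mathrm{GL}(U)\times\mathrm{Sp}(\Lambda')$. Hence
$$\omega\circ\operatorname{Ad}(\sigma,\sigma')=\det(\sigma)\,\sigma\cdot\omega\qquad(\sigma\in\mathrm{GL}(U),\ \sigma'\in\mathrm{Sp}(\Lambda')).\tag{1.5}$$

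For $x=x(Q,x')$, orient $N_x(\mathbb R)$ through Lemma 2(1), using the orientation of $\gamma_Q$ and the complex orientations of $\mathfrak H_x$ and $\mathfrak H_{x'}$.

**PROPOSITION 3.**

1. *The form $\omega$ is closed.*
2. *For $x=x(Q,x')$, the restriction of $\omega$ to $N_x(\mathbb R)$ is $\epsilon\,Q^{g-1}$ times a positive invariant volume form. The sign $\epsilon$ does not depend on $Q$, $x'$ or $D$.*

*Proof.* 1. Evaluate the coefficients of $\Omega$ at a linear form $\ell$ on $U_{\mathbb R}$. The result is the pullback of the symplectic form of $\Lambda'_{\mathbb R}$ under $vw\mapsto\ell(v)w$. Since $\Lambda'$ has rank $2(g-2)$, it follows that $\Omega^{g-1}=0$. Applying $\partial_i$, we get $\Omega^{g-2}\wedge\partial_i\Omega=0$. Therefore
$$d\omega=\Omega^{g-2}\wedge(-\partial_1\Omega\wedge\partial_2\theta+\partial_1\theta\wedge\partial_2\Omega)=0 .$$

2. Let $u_\pm$ be eigenvectors of $x_Q$ with $\det(u_+,u_-)=1$, and let $\Lambda'_\pm$ be the corresponding eigenspaces of $x'$. The Lie algebra of $N_x$ is
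$$\mathfrak n_x=u_+\Lambda'_+\oplus u_-\Lambda'_-\oplus\mathbb Ru_+^2\oplus\mathbb Ru_-^2,$$
of dimension $2g-2$. On it,
$$\theta=\theta_+u_+^2+\theta_-u_-^2,\qquad\Omega=\Omega_+u_+^2+\Omega_-u_-^2 .$$
Here $\theta_\pm$ are the last two coordinates, and $\Omega_\pm$ are the symplectic forms of the spaces $\Lambda'_\pm$, each of dimension $2(n-1)$. By (1.5), we may compute $\omega$ in the basis $u_+,u_-$. We find
$$\omega|_{\mathfrak n_x}=4\binom{g-2}{n-1}(u_+u_-)^{g-1}\ \Omega_+^{n-1}\wedge\Omega_-^{n-1}\wedge\theta_+\wedge\theta_- .$$
The binary form $u_+u_-$ is a nonzero multiple of $Q$. This proves the assertion, apart from the constancy of the sign.

The definitions make sense for real $Q$ and real $x'$ with eigenspaces of equal dimension. The sign does not change when $Q$ and $x'$ are multiplied by the same positive number. Up to such scaling, $M(\mathbb R)$ is transitive on these pairs, and it respects the orientations and $\omega$. So the sign is constant. □

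**4.** *The constant term.* Let $\Delta\subset\mathrm{SL}(U)$ and $\Delta'\subset\mathrm{Sp}(\Lambda')$ be the principal congruence subgroups of level $3$. The group $\Gamma_P=N(\mathbb Z)\rtimes(\Delta\times\Delta')$ is a torsion-free subgroup of $\Gamma$. Put
$$\mathcal A'=\Delta'\backslash\mathfrak H_{g-2},\qquad B=(\Delta\backslash\mathfrak h)\times\mathcal A',\qquad \mathcal Y=\Gamma_P\backslash\big(N(\mathbb R)\times\mathfrak h\times\mathfrak H_{g-2}\big).$$
By (1.3), $\Gamma_P\backslash\mathfrak H_g=\mathcal Y\times\mathbb R_{>0}$. So a class $\alpha$ on $\mathcal A_g$ pulls back to a class $\alpha_{\mathcal Y}$ on $\mathcal Y$.

The projection $\pi:\mathcal Y\to B$ is a bundle with compact oriented fibre $N(\mathbb Z)\backslash N(\mathbb R)$. We regard $V$ as a local system on $B$ and on $\mathcal Y$. Pull $\omega$ back from the first factor of $N(\mathbb R)\times\mathfrak h\times\mathfrak H_{g-2}$. By (1.5) and Proposition 3, it descends to a closed $V$-valued form on $\mathcal Y$. Define, by integration along the fibres,
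$$\mathrm{ct}:H^j(\mathcal A_g)\longrightarrow H^{j-2g+3}(B,V),\qquad \mathrm{ct}(\alpha)=\pi_*(\alpha_{\mathcal Y}\cup[\omega]).\tag{1.6}$$

**PROPOSITION 4.** *The map $\mathrm{ct}$ vanishes on tautological classes.*

*Proof.* The bundle $(\Lambda_{\mathbb R},J)$ has the complex subbundle $U_{\mathbb R}+JU_{\mathbb R}\cong U\otimes\mathbb C$. The inclusion of $U^\perp_{\mathbb R}$ identifies the quotient with $(U^\perp_{\mathbb R}/U_{\mathbb R},J')$. These identifications are $\Gamma_P$-equivariant, so both the subbundle and the quotient come from $B$.

Hence, for tautological $\alpha$, we have $\alpha_{\mathcal Y}=\pi^*\beta$, for some class $\beta$ on $B$. Then $\mathrm{ct}(\alpha)=\beta\cup\pi_*[\omega]$. Finally, $\pi_*[\omega]=0$, because $2g-2<4g-5$. □

**5.** *The constant term of a cycle.* We regard a locally finite invariant sum of oriented submanifolds, with coefficients in $V$, as a closed current on the quotient.

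**THEOREM 5.** *Let $\mathcal X\subset X_{g,D}$ be a $\Gamma$-orbit. Up to a sign depending only on $g$, the class $\mathrm{ct}[\mathcal X]$ is represented by*
$$\sum_{\operatorname{disc}Q=D}\ \sum_{x'\in X_{g-2,D}}\kappa(Q,x')\ (\gamma_Q\otimes Q^{g-1})\times\mathfrak H_{x'} .\tag{1.7}$$
*The function $\kappa$ is nonnegative, invariant under $M(\mathbb Z)$, and not identically zero. If $D$ is fundamental, then $\kappa$ is constant.*

*Proof.* On $\mathcal Y\times\mathbb R_{>0}$, write $\sum_{x\in\mathcal X}\mathfrak H_x=\mathcal Z_1+\mathcal Z_2$, where $\mathcal Z_1$ is the sum over those $x$ which preserve $U$.

Every homology class of $\mathcal Y\times\mathbb R_{>0}$ is represented by a compact cycle in $\mathcal Y$, placed at any level $t$ we wish. By Lemma 2(2), this cycle misses $\mathcal Z_2$ when $t$ is small. So $\mathcal Z_2$ has class zero.

By Lemmas 1(2) and 2(1), $\mathcal Z_1=\mathcal C\times\mathbb R_{>0}$. The cycle $\mathcal C$ has one term
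$$u_xN_{x(Q,x')}(\mathbb R)\times\gamma_Q\times\mathfrak H_{x'}$$
for each $x=u_x\,x(Q,x')\,u_x^{-1}$ in $\mathcal X$, with $u_x\in N(\mathbb Q)$. Thus $\mathrm{ct}[\mathcal X]$ is represented, up to sign, by the direct image under $\pi$ of the current $\mathcal C\wedge\omega$.

The elements of $\mathcal X$ of a given type fall into finitely many $N(\mathbb Z)$-orbits, because $\mathcal C$ is locally finite and the fibres of $\pi$ are compact. The orbit of $x$ contributes to a fibre the compact manifold
$$F_x=N_x(\mathbb Z)\backslash u_xN_{x(Q,x')}(\mathbb R).$$
Since $\omega$ is pulled back from $N(\mathbb R)$, the direct image is (1.7), up to sign, with
$$\kappa(Q,x')\,Q^{g-1}=\epsilon\sum_x\int_{F_x}\omega .\tag{1.8}$$
Here $x$ runs over the elements of $\mathcal X$ of type $(Q,x')$, modulo $N(\mathbb Z)$. By Proposition 3 and the left invariance of $\omega$, each such $x$ makes a positive contribution to $\kappa$. By Lemma 1(1), some type occurs. Invariance under $M(\mathbb Z)$ follows from (1.5).

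Now let $D$ be fundamental. By Lemma 1(3), the sum (1.8) has exactly one term, namely $x=x(Q,x')$, and $\kappa$ does not depend on $x'$. We have to show that it does not depend on $Q$.

The elements of $N_x(\mathbb Z)$ correspond to the $\mathcal O$-linear sections of $\Lambda\to\Lambda/U^\perp$. So they act on $U^-$ by $v\mapsto v+A_1v+A_2v$, with arbitrary
$$A_1\in\operatorname{Hom}_{\mathcal O}(U^-,\Lambda'),\qquad A_2\in\operatorname{Hom}_{\mathcal O}(U^-,U).$$
The map $A_1$ is the image of the element modulo the centre of $N$, and the elements with $A_1=0$ are those in the centre. Hence $N_x(\mathbb Z)$ has the same covolume as the lattice
$$L_x=\{\xi\in\mathfrak n_x\mid\xi U^-\subset\Lambda\}\cong\operatorname{Hom}_{\mathcal O}(U^-,\Lambda')\oplus\operatorname{Hom}_{\mathcal O}(U^-,U).$$
For a basis $\xi_1,\dots,\xi_{2g-2}$ of $L_x$, we get
$$\kappa(Q,x')\,Q^{g-1}=\pm\,\omega(\xi_1,\dots,\xi_{2g-2}).\tag{1.9}$$
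In particular, $\kappa(Q,x')$ is a positive rational number.

Let $Q_1$ be another form of discriminant $D$, and let $p$ be a prime. Each of $x_Q$ and $x_{Q_1}$ makes $U\otimes\mathbb Z_p$ a free module of rank one over $\mathcal O\otimes\mathbb Z_p$. So $\sigma x_Q\sigma^{-1}=x_{Q_1}$, for some $\sigma\in\mathrm{GL}(U\otimes\mathbb Z_p)$. This $\sigma$ carries $L_{x(Q,x')}\otimes\mathbb Z_p$ onto $L_{x(Q_1,x')}\otimes\mathbb Z_p$, and it carries $Q$ to a unit multiple of $Q_1$. By (1.5) and (1.9), the ratio $\kappa(Q,x')/\kappa(Q_1,x')$ is a $p$-adic unit. It is positive and $p$ is arbitrary, so it equals $1$. □

## 2. Reduction to closed geodesics

**1.** *A positive functional.* Put $h=g-2=2l$. For $x'\in X_{h,D}$, let $\Delta'_{x'}$ be its stabilizer in $\Delta'$. The variety $S_{x'}=\Delta'_{x'}\backslash\mathfrak H_{x'}$ has dimension $l(l+1)$, and it maps finitely to $\mathcal A'$. Let $[S_{x'}]\in H^{2l^2}(\mathcal A')$ be the direct image of its fundamental class. The next proposition uses the pairing by which the tautological projection is defined in [C-M-O-P].

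**PROPOSITION 6.** *There is a linear functional $\mu$ on $H^{2l^2}(\mathcal A')$ such that $\mu[S_{x'}]>0$, for all $D$ and all $x'\in X_{h,D}$.*

*Proof.* Let $\overline{\mathcal A}'$ be a smooth projective toroidal compactification of $\mathcal A'$, lying over a toroidal compactification of $\mathcal A_h$. The Hodge bundle has a canonical extension to it [F-C]. We use two facts.

(a) The kernel of $H^*(\overline{\mathcal A}')\to H^*(\mathcal A')$ is the sum of the Gysin images from desingularizations of the boundary divisors ([De, Cor. 8.2.8]).

(b) The top Chern class $\lambda_h$ of the Hodge bundle restricts to zero on the boundary of a toroidal compactification. This is the main theorem of [C-M-O-P].

Suppose that $\alpha\in H^{2l^2}(\mathcal A')$ extends to a class $\bar\alpha$ on $\overline{\mathcal A}'$. By (a) and (b), the number
$$\mu(\alpha)=\int_{\overline{\mathcal A}'}\bar\alpha\,\lambda_h\,\lambda_1^{\,l(l-1)}$$
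does not depend on the extension. Extend $\mu$ linearly, in any way, to all of $H^{2l^2}(\mathcal A')$.

Let $\overline S$ be a smooth projective toroidal compactification of $S_{x'}$. Choose a smooth modification $\widetilde S\to\overline S$, with normal crossings boundary, on which the map to $\overline{\mathcal A}'$ is defined. The canonical extensions of the Hodge bundle on $\overline S$ and on $\overline{\mathcal A}'$ have the same pullback to $\widetilde S$. Indeed, both pullbacks are the canonical extension attached to one variation of Hodge structure with unipotent local monodromy. Therefore
$$\mu[S_{x'}]=\int_{\overline S}\lambda_h\lambda_1^{\,l(l-1)}.$$

The group $\Delta'_{x'}$ is neat, and $\overline S$ has even dimension. By Mumford's proportionality theorem [M, Th. 3.2], this Chern number is a positive multiple of the corresponding number on the compact dual $\mathrm{LG}_l\times\mathrm{LG}_l$. Here $\mathrm{LG}_l$ is the Lagrangian Grassmannian of $\mathbb C^{2l}$. Let $T_1,T_2$ be the duals of the two universal subbundles. The number in question is
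$$\int_{\mathrm{LG}_l\times\mathrm{LG}_l}c_l(T_1)\,c_l(T_2)\,\big(c_1(T_1)+c_1(T_2)\big)^{l(l-1)} .$$
The class $c_l(T_i)$ is represented by the Lagrangians containing a fixed nonzero vector, and these form a copy of $\mathrm{LG}_{l-1}$. So the number is the degree of $\mathrm{LG}_{l-1}\times\mathrm{LG}_{l-1}$ with respect to an ample class, which is positive. □

**2.** *The obstruction.* By a *weight function* we mean a real $\mathrm{SL}_2(\mathbb Z)$-invariant function $w$ on integral binary quadratic forms, supported on finitely many discriminants. Let
$$c_g(w)\in H^1(\Delta\backslash\mathfrak h,V)$$
be the class of the current $\sum_Qw(Q)\,\gamma_Q\otimes Q^{g-1}$. This current is supported on finitely many closed geodesics. Denote by $1_D$ the characteristic function of the forms of discriminant $D$.

**THEOREM 7.** *There is a linear map*
$$\rho:H^{2n^2}(\mathcal A_g)\longrightarrow H^1(\Delta\backslash\mathfrak h,V)$$
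*which vanishes on tautological classes and has the following property. For each $\Gamma$-orbit $\mathcal X\subset X_{g,D}$,*
$$\rho[\mathcal X]=c_g(w_{\mathcal X}),$$
*where $w_{\mathcal X}$ is a nonzero, nonnegative weight function supported on discriminant $D$. If $D$ is fundamental, $w_{\mathcal X}$ is a positive multiple of $1_D$.*

*Proof.* We have $2n^2-2g+3=1+2l^2$. Project $\mathrm{ct}(\alpha)$ to the Künneth component $H^1(\Delta\backslash\mathfrak h,V)\otimes H^{2l^2}(\mathcal A')$, and apply $1\otimes\mu$. With the sign of Theorem 5, this defines $\rho$. By Proposition 4, it vanishes on tautological classes. By Theorem 5, $\rho[\mathcal X]=c_g(w_{\mathcal X})$, where
$$w_{\mathcal X}(Q)=\sum_{x'\in\Delta'\backslash X_{g-2,D}}\kappa(Q,x')\,\mu[S_{x'}].$$
The properties of $w_{\mathcal X}$ follow from those of $\kappa$ and from Proposition 6. □

## 3. Nonvanishing of the geodesic cycles

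In this section $g\ge6$ is even and $m=g-1$. Thus $m$ is odd, and $V$ consists of the binary forms of degree $2m$. By Theorem 7, to prove that $Z_{g,D}$ is not tautological, it suffices to prove that $c_g(1_D)\ne0$.

**1.** *Proof of Theorem C.* The class in $H^1(\Delta\backslash\mathfrak h,V\otimes\mathbb C)$ of $f(z)(X-zY)^{2m}dz$ has a compactly supported representative, because $f$ is cuspidal. Pair this representative with $c_g(1_D)$, using the invariant bilinear form on $V$. The result is a nonzero constant times
$$r_D(f)=\sum_Q\int_{\mathrm{SL}_2(\mathbb Z)_Q\backslash\gamma_Q}f(z)\,Q(z,1)^m\,dz ,$$
where $Q$ runs over the classes of forms of discriminant $D$.

Let $\sum b(j)q^j$ be the eigenform of weight $g+\frac12$ in Kohnen's plus space which corresponds to $f$. By [K1, Th. 3], $r_D(f)$ is a nonzero constant times $b(D)\overline{b(1)}$. By [K-Z1, Th. 1], $|b(1)|^2$ and $|b(D)|^2$ are positive constants times $L(g,f)$ and $L(g,f\otimes\chi_D)$, respectively. So (0.1) gives $r_D(f)\ne0$, and hence $c_g(1_D)\neq0$. □

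**2.** *A polynomial identity.* The remaining proofs rest on the following lemma. For $w=1_D$, compare [K-Z2] and [Z2]. We write $a,b,c$ for the coefficients of $Q$.

**LEMMA 8.** *Suppose that $c_g(w)=0$. Then there are real numbers $\alpha$ and $\alpha_r$ ($r\in\mathbb Q$) such that, for every $r\in\mathbb Q$,*
$$\sum_{aQ(r,1)<0}\operatorname{sgn}(a)\,w(Q)\,Q(X,Y)^m=\alpha Y^{2m}-\alpha_r(X-rY)^{2m}.\tag{3.1}$$
*The sum has finitely many nonzero terms.*

*Proof.* By assumption, the current defining $c_g(w)$ equals $d\Phi$, for a $\Delta$-equivariant $V$-valued distribution $\Phi$ on $\mathfrak h$. Thus $\Phi$ is a locally constant function away from the geodesics, and each $\gamma_Q$ contributes a jump of $w(Q)Q^m$ across it.

The geodesics project to a compact subset of $\Delta\backslash\mathfrak h$. So every cusp has a horoball which meets none of them. On this horoball $\Phi$ is constant, and its value is fixed by the stabilizer of the cusp in $\Delta$. Hence the value is a multiple of $Y^{2m}$ at $\infty$, and a multiple of $(X-rY)^{2m}$ at $r$.

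Join the two horoballs by a segment of the line $\operatorname{Re}z=r$. It crosses $\gamma_Q$ exactly when $r$ lies between the roots of $Q$, that is, when $aQ(r,1)<0$. The geodesic runs from left to right exactly when $a>0$. Adding up the jumps gives (3.1). □

For $r=0$, we may combine the terms $Q$ and $-Q$. Since $m$ is odd, we get
$$\sum_{a>0>c}\big(w(Q)+w(-Q)\big)\,Q(X,Y)^m=\alpha Y^{2m}-\alpha_0X^{2m}.\tag{3.2}$$

**3.** *Proof of Theorem A.* Here $D\ge5$, so $g\ge12$. Suppose that $c_g(1_D)=0$. For real $r$, put
$$F(r)=\sum_{\substack{\operatorname{disc}Q=D\\ a<0<Q(r,1)}}Q(r,1)^m .$$
For $a=-A$, we have
$$4A\,Q(r,1)=D-(2Ar-b)^2 .$$
So for each $A$ there are at most $2\sqrt D+1$ terms, each at most $(D/4A)^m$. Hence the series converges uniformly, and $F$ is continuous, of period $1$.

Evaluating (3.1) at $(X,Y)=(r,1)$ gives $-2F(r)=\alpha$, for all rational $r$. Thus $F$ is constant, and $\int_0^1F(r)e^{2\pi ir}dr=0$.

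We compute this integral by unfolding the sum over $b$ and substituting $2Ar-b=v\sqrt D$. After removing the factor $(D/4)^m\sqrt D/2$, we get
$$\sum_{A\ge1}A^{-g}\,S_A\,I\Big(\frac{\pi\sqrt D}{A}\Big)=0,\tag{3.3}$$
where
$$S_A=\sum_{\substack{b\bmod 2A\\ b^2\equiv D\ (4A)}}e^{\pi ib/A},\qquad I(y)=\int_{-1}^1(1-v^2)^m\cos(yv)\,dv .$$
We have $S_1=\pm1$, $|S_A|\le2A$ and $|I(y)|\le I(0)$. So (3.3) implies
$$\frac{|I(\pi\sqrt D)|}{I(0)}\le2\sum_{A\ge2}A^{1-g}\le2^{3-g}.\tag{3.4}$$

Put $k=g-\frac12$, and let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_k$. By Poisson's integral and the product formula for $J_k$ ([Wat, §3.3 and Ch. XV]),
$$\frac{I(y)}{I(0)}=\prod_{i\ge1}\Big(1-\frac{y^2}{j_i^2}\Big),\qquad j_1>k,\qquad\sum_{i\ge1}\frac1{j_i^2}=\frac1{4(k+1)} .$$
Take $y=\pi\sqrt D$. The assumptions $g\ge5\sqrt D$ and $D\ge5$ give $y^2\le k^2/2$. Since $1-t\ge4^{-t}$ for $0\le t\le\frac12$, we obtain
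$$\frac{I(y)}{I(0)}\ge4^{-y^2/(4(k+1))}\ge2^{-g/4}.$$
This contradicts (3.4), because $g>4$. □

**4.** *Proof of Theorem B.* Let $\mathcal Q$ be the finite set of forms of discriminant $D$ with $a>0>c$. Siegel's formula (see [Z1]) states that
$$-\sum_{Q\in\mathcal Q}c=\sum_{\substack{|b|<\sqrt D\\ b\equiv D\ (2)}}\sigma_1\Big(\frac{D-b^2}4\Big)=60\,\zeta_E(-1)=-5\,L(-1,\chi_D).$$
The $3$-adic $L$-function of $\chi_D$ takes the value $(1-3\chi_D(3))L(-1,\chi_D)$ at $-1$. At $0$ it takes the value $h(-3D)$, the class number of $\mathbb Q(\sqrt{-3D})$. These two values are congruent modulo $3$ ([Was, Th. 5.11 and Cor. 5.13]). So our hypothesis gives
$$\sum_{Q\in\mathcal Q}c\not\equiv0\pmod3.\tag{3.5}$$

Suppose that $c_g(1_D)=0$. In (3.2), put $Y=1$, differentiate in $X$, and divide by $2m$. Writing $Q$ for $Q(X,1)$, we find that the integral polynomial
$$R(X)=\sum_{Q\in\mathcal Q}Q'\,Q^{m-1}$$
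is a constant multiple of $X^{2m-1}$. As $m\ge5$, its coefficients of $X$, $X^3$ and $X^5$ vanish. We show that this is impossible modulo $3$.

Since $D\equiv2$, we have $ac\equiv b^2+1\not\equiv0\pmod 3$. Put $\beta=b/c\in\mathbb F_3$. In $\mathbb F_3[X]$, we then have $Q=c\,p_\beta$, where
$$p_0=1+X^2,\qquad p_{\pm1}=1\pm X-X^2 .$$
Let $e_\beta\in\mathbb F_3$ be the sum of $c$ over the forms in $\mathcal Q$ with the given $\beta$. Since $c^m=c$ in $\mathbb F_3$,
$$R\equiv\sum_\beta e_\beta\,p_\beta'\,p_\beta^{m-1}.$$

The involution $b\mapsto-b$ shows that $e_1=e_{-1}$. The forms with $\beta=0$ satisfy $a\equiv c$, and they are permuted by $(a,b,c)\mapsto(-c,b,-a)$. So $e_0=-e_0$, that is, $e_0=0$. By (3.5), $e_1\ne0$.

Put $p=p_1$. Since $p_{-1}(X)=p(-X)$, the reduction of $R$ is $2e_1$ times the odd part of $p'p^{m-1}$. In $\mathbb F_3[[X]]$,
$$\frac{p'}{p}=1+X^2-X^3-X^4+O(X^6).$$
If $3\nmid m$, the coefficient of $X$ in $p^m\cdot p'/p$ is $m\ne0$. If $m=3m_1$, then $p^m=1+m_1X^3+O(X^6)$. The coefficients of $X^3$ and $X^5$ in $p^m\cdot p'/p$ are then $m_1-1$ and $m_1$, and they do not both vanish. In either case we have a contradiction. Hence $c_g(1_D)\ne0$.

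It remains to count the fields. The prime $3$ is inert in a proportion $3/8$ of the real quadratic fields. As $D$ runs over their discriminants, $-3D$ runs over the negative fundamental discriminants congruent to $3$ modulo $9$. By the Davenport–Heilbronn theorem in arithmetic progressions [N-H], the $3$-torsion subgroup of the class group has average order $2$ in this family. So the class number is prime to $3$ on a subset of lower density at least $1/2$. This gives $3/16$. Finally, $h(-15)=h(-24)=h(-51)=2$. □

**5.** *Proof of Theorem D.* We need the following lemma, whose proof is the Wronskian argument of [N-S].

**LEMMA 9.** *Let $Q_1,\dots,Q_d$, with $d\ge2$, be pairwise coprime nonzero binary quadratic forms. If $m>d(d-2)$, then $Q_1^m,\dots,Q_d^m$ are linearly independent.*

*Proof.* After a linear change of variables, we may regard the $Q_i$ as pairwise coprime polynomials in one variable, of degree exactly two. Take a minimal linear relation, involving $e$ of the powers. Then $3\le e\le d$.

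The Wronskian $W$ of any $e-1$ of these powers is nonzero. Up to a nonzero constant, it does not depend on which power is omitted. Hence $W$ is divisible by $Q_i^{m-e+2}$, for each of the $e$ indices. Comparing degrees gives
$$2e(m-e+2)\le\deg W\le2m(e-1).$$
Thus $m\le e(e-2)\le d(d-2)$, a contradiction. □

Let $\mathcal X_i\subset X_{g,D_i}$ be an orbit which defines $Z_i$, and put $w_i=w_{\mathcal X_i}$. Suppose that $\sum_it_i[\mathcal X_i]$ is tautological, with $t_i\in\mathbb R$. By Theorem 7, $c_g(\sum_it_iw_i)=0$. So (3.2) gives
$$\sum_{i=1}^s t_i\sum_{\substack{\operatorname{disc}Q=D_i\\ a>0>c}}\big(w_i(Q)+w_i(-Q)\big)\,Q^m=\alpha\,(Y^2)^m-\alpha_0\,(X^2)^m .\tag{3.6}$$

The forms on the left are irreducible over $\mathbb Q$. No two of them are proportional, since the fields are distinct and $a>0$. Together with $X^2$ and $Y^2$, they make up $\nu+2$ pairwise coprime forms, where $\nu=\sum_i\nu(D_i)$. The assumption $g>(\nu+1)^2$ says that $m>\nu(\nu+2)$. By Lemma 9, every coefficient in (3.6) is zero.

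Every $\mathrm{SL}_2(\mathbb Z)$-class of forms of discriminant $D_i$ contains a reduced form, and a reduced form has $ac<0$. The function $w_i$ is invariant, nonnegative and nonzero. So $w_i(Q)+w_i(-Q)>0$, for some $Q$ of discriminant $D_i$ with $a>0>c$. Therefore $t_i=0$, for all $i$. □
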